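# The dual Steenrod algebra for cyclic and dihedral groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a finite cyclic or dihedral group and $p$ any prime. We decompose $H\underline{\mathbb Z}_{(p)}\wedge H\underline{\mathbb Z}_{(p)}$ and $H\underline{\mathbb F}_p\wedge H\underline{\mathbb F}_p$ explicitly, as tensor products of wedges of two-cell modules. We construct multiplicative generators, and for the even generators we prove closed formulas for the coproduct and $p$-th powers. For cyclic $p$-groups and dihedral $2$-groups, it follows that every classical Steenrod operation has a stable $RO(G)$-graded lift.

## 1. Introduction

Yan [Y] computed the $RO(C_{2^n})$-graded coefficients of $H\underline{\mathbb F}_2$, and named the $C_{2^n}$-equivariant Steenrod algebra as the first intended application. The best previous results on that problem are as follows.

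- Hu and Kriz [HK] computed the dual Steenrod algebra for $C_2$. Sankar and Wilson [SW] decomposed it as a module for $C_p$, and Hu, Kriz, Somberg and Zou [HKSZ] determined its structure maps.
- Sankar [S] split it, for any $p$-group, into the homologies of certain infinite Steinberg summands. Hahn and Wilson [HW] identified it, for $C_{p^n}$, with the homology of $\Omega^\lambda S^{\lambda+1}$. Neither paper computes these homologies for larger groups.
- Georgakopoulos computed the Borel version for $C_{2^n}$ [G2], and found a failure of flatness that obstructs the Hu–Kriz method for $C_4$ [G1].
- Hill and Hopkins [HH] computed the version relative to $MU^{((C_{2^n}))}$. For the absolute version they give a Tor description and a spectral sequence, which they evaluate for $C_2$.
- Pan [P] computed the integer-graded part of the $C_{p^n}$-Steenrod algebra, extending Caruso [C]. Bhattacharya, Waugh, Zeng and Zou [BWZZ] constructed operations for all finite groups, including lifts of $Sq^{k|G|}$.

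To my knowledge, no explicit decomposition into finite pieces was known for any group of order divisible by $p^2$. We give one for all finite subgroups of $O(2)$. These include all $C_{p^n}$, the Klein four-group and the nonabelian dihedral groups.

### Notation

Fix a prime $p$ and a finite subgroup $G\subset O(2)$. Write $C_n$ for the group of $n$ rotations, and $\nu$ for the $p$-adic valuation. Put
$$H=H\underline{\mathbb Z}_{(p)},\qquad \mathbb F=H\underline{\mathbb F}_p,\qquad A=H\wedge H.$$
We regard $A$ as an $H$-algebra through the left unit, and write $\otimes$ for the smash product over $H$.

Let $L^k$ be $\mathbb C$, with $z\in SO(2)$ acting by $z^k$ and a fixed reflection acting by conjugation. Set
$$W_k=L^1+\dots+L^k,\qquad \lambda_v=L^{p^v},\qquad \delta_v=\lambda_{v+1}-\lambda_v .$$
The $p$-th power map $S^{\lambda_v}\to S^{\lambda_{v+1}}$ and its transfer define classes $\theta_v\in\pi_{-\delta_v}H$ and $\kappa_v\in\pi_{\delta_v}H$, with $\theta_v\kappa_v=p$. Let
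$$\Theta_v=\operatorname{cofib}(\theta_v:\Sigma^{-\delta_v}H\to H),$$
with bottom cell $\iota:H\to\Theta_v$. We write $a_V:S^0\to S^V$ for the Euler class.

### Results

**Theorem A.** For $i\ge1$ and $v\ge0$ there are classes
$$\xi_{i,v}\in\pi_{W_{p^{i+v}}-W_{p^v}}A,\qquad \theta_v\,\xi_{i,v}=0,$$
lifting Milnor's $\xi_i^{p^v}$, and extensions $\hat\xi_{i,v}$ of these classes over $\Theta_v$, which give an equivalence of $H$-modules
$$\bigotimes_{i\ge1}\Big(H\vee\bigvee_{r\ge1}\Sigma^{W_{rp^i}-W_r}\,\Theta_{\nu(r)}\Big)\xrightarrow{\ \simeq\ }H\wedge H. \tag{1}$$
If $r=\sum d_wp^w$ in base $p$ and $v=\nu(r)$, the summand $(i,r)$ maps by
$$\hat\xi_{i,v}\,\xi_{i,v}^{\,d_v-1}\prod_{w>v}\xi_{i,w}^{\,d_w}.$$
Tensoring (1) with $\mathbb F\vee\Sigma\mathbb F$ gives $\mathbb F\wedge\mathbb F$.

Here $|\xi_i|=2p^i-2$, also when $p=2$.

Let $Q_v\subset\underline{\mathbb F}_p$ be the sub-Mackey functor whose value on $G/K$ is $0$ if $K\supset C_{p^{v+1}}$ and $\mathbb F_p$ otherwise.

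**Theorem B.**

1. $\Theta_v\simeq\Sigma^{-\delta_v}HQ_v$.
2. If $v<w$, then $\Theta_v\otimes\Theta_w\simeq\Theta_v\vee\Sigma\Theta_v$.
3. If $p$ is odd, then $\Theta_v\otimes\Theta_v\simeq\Theta_v\vee\Sigma^{1-\delta_v}\Theta_v$.
4. If $p=2$ and $G\subset SO(2)$, put $N_v=\mathbb F\wedge S(\lambda_{v+1})_+$. Then
$$\Theta_v\otimes\Theta_v\simeq\Sigma^{-\delta_v}N_v,\qquad \Theta_v\otimes N_v\simeq\Theta_v\wedge(S^0\vee S^1)^{\wedge2}.$$

These rules multiply out (1) completely for cyclic groups. For $G=C_{p^n}$, the module $A$ is the wedge of $H$ with explicit $RO(G)$-suspensions of $HQ_0,\dots,HQ_n=\mathbb F$ and, if $p=2$, of $N_0,\dots,N_{n-1}$.

Put $\xi_{0,v}=1$ and $\alpha_v=a_{W_{p^v}}^{\,p-1}$. Let $\Delta=1\wedge\eta\wedge1:A\to H\wedge H\wedge H$, and let $\eta_R$ be the right unit.

**Theorem C.** For all $i,v\ge0$,
$$\Delta\,\xi_{i,v}=\sum_{j=0}^i\xi_{i-j,\,v+j}\otimes\xi_{j,v},\qquad
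\kappa_{i+v}\,\xi_{i,v}^{\,p}=\eta_R(\kappa_v)\,\xi_{i,v+1}+\alpha_v\,\xi_{i+1,v}.$$
In particular, $\eta_R(\kappa_v)=\kappa_v-\alpha_v\xi_{1,v}$.

**Corollary D.**

1. If $G$ is a $p$-group, every homogeneous element of the mod $p$ Steenrod algebra underlies a stable operation $\mathbb F\to\Sigma^V\mathbb F$ for some $V\in RO(G)$.
2. If $G\supset C_{p^2}$, then $\pi_\star(\mathbb F\wedge\mathbb F)$ is not flat over $\pi_\star\mathbb F$.

By contrast, only the span of $1$ and $\beta$ lifts in integer degrees, already for $C_p$ [C].

I do not give a full list of relations or coproducts for the extensions $\hat\xi_{i,v}$. For dihedral groups at $p=2$, I do not split the tensor powers of $\Theta_v$ further.

The generators come from Milnor's method [Mi], applied to Steenrod's splitting of symmetric products [D] in place of a free basis. This is why flatness is not needed. The idea of proving an equivalence by a Tate comparison and a dimension count is from [SW].

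## 2. Coefficients

Write $H[X]=H\wedge X$. The reduced free abelian group $\tilde{\mathbb Z}[X]$ on a based $G$-complex models $\Omega^\infty(H\underline{\mathbb Z}\wedge X)$ [dS]. So a based $G$-map $X'\to\tilde{\mathbb Z}[X]$ induces a module map $H[X']\to H[X]$, compatibly with sums, smash products and composition.

For example, the power map $S^{L^k}\to S^{L^{kq}}$ has the transfer $z\mapsto\sum_{y^q=z}[y]$, with roots counted by multiplicity. Their composite is $q$. If $p\nmid q$, we identify $H[S^{L^k}]$ with $H[S^{L^{kq}}]$ using $q^{-1}$ times the power map. Thus $L^k=\lambda_{\nu(k)}$ in all gradings, and
$$W_m=m\lambda_0+\sum_{w\ge0}\lfloor m/p^{w+1}\rfloor\,\delta_w. \tag{2}$$
Hence $W_{a+b}-W_a-W_b=\sum_{w\in I}\delta_w$, where $I$ is the set of positions that produce a carry when $a$ and $b$ are added in base $p$. In particular, the products in Theorem A have the stated degrees.

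An element of $\pi_0^GH=\mathbb Z_{(p)}$ is determined by its underlying degree. So $\pi_\star A$ is commutative in degrees spanned by the $\lambda_v$. Call a class *spherical* if it comes from the $p$-local sphere. The two units of $A$ agree on spherical classes, which include the identifications just made.

Let $R_v=H(\underline{\mathbb F}_p/Q_v)$.

**Lemma 2.1.**

1. There is a cofiber sequence $\Sigma^{\delta_v}H\xrightarrow{\kappa_v}H\to R_v$ whose second map is the quotient. For $j\le v$, the class $a_{\lambda_j}$ acts invertibly on $R_v$.
2. $\Sigma^{\delta_v}\Theta_v\simeq HQ_v$. In particular, $p$ acts by zero on $\Theta_v$.
3. If $v<w$, then $\kappa_w$ acts invertibly on $\Theta_v$, and $\theta_w$ acts by zero.

*Proof.* (1) Put $C=C_{p^{v+1}}$, and let $R$ be the cofiber of the transfer $H[S^{\lambda_{v+1}}]\to H[S^{\lambda_v}]$.

If $K\not\supset C$, the two representations are isomorphic over a Sylow $p$-subgroup of $K$. The transfer has underlying degree one, so it is an equivalence over that subgroup. Hence $\pi_*^KR=0$.

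If $K\supset C$, use $\pi^K_*H[X]=H_*(\tilde C_*(X;\mathbb Z_{(p)})^K)$. Regard $S^{\lambda_v}$ as the suspension of a polygon, and $S^{\lambda_{v+1}}$ as its quotient by $C$. On $K$-invariant reduced chains, the transfer is $p$ in degree $0$ and an isomorphism in degrees $1$ and $2$.

Thus $R\simeq R_v$, and $H\to H[S^{\lambda_v}]\to R$ is the quotient map. For $j\le v$, no isotropy group of $S(\lambda_j)$ contains $C$, so $a_{\lambda_j}$ is invertible on $R$. Now desuspend by $\lambda_v$.

(2) The octahedral axiom for $\kappa_v\theta_v=p$ gives a cofiber sequence $\Sigma^{\delta_v}\Theta_v\to\mathbb F\to R_v$.

(3) We have $\Phi^KR_w=0$ if $K\not\supset C_{p^{w+1}}$, and $\Phi^K\Theta_v=0$ otherwise. So $\Theta_v\otimes R_w=0$, and $\kappa_w$ is invertible on $\Theta_v$. Since $\theta_w\kappa_w=p$ acts by zero, so does $\theta_w$. ∎

This proves Theorem B(1) and B(2).

The next lemma is used only for Theorem C. For cyclic $p$-groups, compare [Z].

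**Lemma 2.2.** Let $\delta_I=\sum_{w\in I}\delta_w$ for a finite set $I$. Elements of $\pi_{\delta_I}H$ and of $\pi_{-\delta_I}H$ are determined by their underlying degrees.

*Proof.* Induct on $|I|$. Put $w=\max I$ and $I'=I\setminus\{w\}$.

By Lemma 2.1(1), the kernel of $\kappa_w:\pi_{-\delta_I}H\to\pi_{-\delta_{I'}}H$ is a quotient of $\pi_1R_w=0$. This handles $-\delta_I$.

The cokernel of $\kappa_w:\pi_{\delta_{I'}}H\to\pi_{\delta_I}H$ embeds in $\pi_{\lambda_{w+1}}R_w$. If $R_w\neq0$, this group is $\tilde H^0(S^{\lambda_{w+1}}/G;\mathbb F_p)=0$. So $\pi_{\delta_I}H$ is generated by $\prod_{u\in I}\kappa_u$, which has degree one. ∎

## 3. The generators

### Steenrod's splitting

For a finite based $G$-complex $X$, let $SP\,X$ be its infinite symmetric product, and put $P_kX=X^{\wedge k}/\Sigma_k$. Write $y_I=\prod_{j\in I}y_j$. The formulas
$$c_k(y_1\cdots y_n)=\sum_{|I|=k}[y_I],\qquad e_m(y_1\cdots y_m)=\prod_{j=1}^m([y_j]-[1])$$
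define natural maps $c_k:H[SP\,X_+]\to H[P_kX]$ and $e_m:H[P_mX]\to H[SP\,X_+]$.

Inclusion–exclusion shows that $c_ke_m$ is the identity for $k=m$ and zero otherwise. It also shows that $\sum e_mc_m$ is the identity on each finite symmetric power. Hence $H[SP\,X_+]\simeq\bigvee_mH[P_mX]$.

Viewing $c_k$ as a map of spectra $SP\,X_+\to H\wedge P_kX$, define
$$g^X_{m,k}:\ H[P_mX]\xrightarrow{e_m}H\wedge SP\,X_+\xrightarrow{1\wedge c_k}A\wedge P_kX .$$
These maps are natural in $X$.

First take $X=S^{L^1}$. Elementary symmetric functions identify $P_kX$ with $S^{W_k}$, and $\mathbb P=SP\,X$ is an equivariant $\mathbb{CP}^\infty$. We obtain classes $g_{m,k}\in\pi_{W_m-W_k}A$, and we define
$$\xi_{i,v}=g_{p^{i+v},\,p^v}.$$

### Symmetric powers of a Moore space

Let $Y_v$ be the one-point compactification of
$$\{(y,\zeta)\in\lambda_v\times S(\lambda_{v+1}) : y^p=|y|^p\zeta\}.$$
It is the mapping cone of the $p$-fold cover $S(\lambda_v)\to S(\lambda_{v+1})$. The projection $q:Y_v\to S^{\lambda_v}$ collapses the circle $y=0$. The Puppe sequence gives a cofiber sequence
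$$Y_v\xrightarrow{q}S^{\lambda_v}\xrightarrow{\theta_v}S^{\lambda_{v+1}}.$$
Therefore
$$\Sigma H[Y_v]\simeq\Sigma^{\lambda_{v+1}}\Theta_v\simeq\Sigma^{\lambda_v}HQ_v. \tag{3}$$

**Lemma 3.1.** Let $k=p^v$ and $M_k=H[P_kY_0]$. The $H$-linear dual of $M_k$ is $\Sigma^{-W_k}\Theta_v$, and the dual of $P_kq:M_k\to H[S^{W_k}]$ is $\iota$.

*Proof.* Let $\sigma_j$ be the elementary symmetric functions. The map $P_kq$ factors through the equivariant map
$$f:P_kY_0\to S^{W_{k-1}}\wedge Y_v,\qquad \{(y_j,\zeta_j)\}\mapsto\Big(\sigma_1(y),\dots,\sigma_{k-1}(y);\ \prod y_j,\ \prod\zeta_j\Big).$$
It suffices to show that $H\wedge f$ is an equivalence.

A point of the target other than the basepoint determines the multiset $\{y_j\}$. It also determines $\zeta_j$ whenever $y_j\ne0$. If no $y_j$ vanishes, the fiber of $f$ is a point, as it is over the basepoint. If exactly $r\geq1$ of them vanish, the fiber is a fiber of the multiplication map $(S^1)^r/\Sigma_r\to S^1$. This is an $(r-1)$-simplex [Mo].

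Let $K$ be a $p$-subgroup of $G$. By Smith theory, the fibers of $f^K$ are nonempty and $\mathbb F_p$-acyclic. The fixed sets are compact polyhedra, so by the Vietoris–Begle theorem $f^K$ is a mod $p$ homology equivalence, and hence a $p$-local one. Thus $\Phi^K(H\wedge f)$ is an equivalence.

If $K$ is not a $p$-group, then $\Phi^KH=0$, because the unit is a transfer from a Sylow subgroup. ∎

Fix $i\ge1$ and $v\ge0$. Put $\ell=i+v$, $k=p^v$ and $m=p^\ell$. Dualizing $g^{Y_0}_{m,k}:M_m\to A\otimes M_k$ gives
$$\gamma:\Sigma^{W_m-W_k}\Theta_v\to A\otimes\Theta_\ell,\qquad \gamma\circ\iota=\xi_{i,v}\otimes\iota. \tag{4}$$
The equation follows from naturality for $q:Y_0\to S^{L^1}$.

### The underlying classes

For an $H$-module $M$, let $h_*M$ be the underlying homotopy of $M/p$. Then $h_*\Theta_v$ has a basis $\iota_0,\iota_1$ in degrees $0,1$.

Milnor's algebra $\mathcal A_*$ is free over $\mathbb F_p[\xi_1,\xi_2,\dots]$ on the square-free monomials in $\tau_0,\tau_1,\dots$. For $p=2$ we use the notation in which $\tau_j^2=\xi_{j+1}$. The subalgebra $h_*A=H_*(H\mathbb Z;\mathbb F_p)$ is the kernel of the Bockstein derivation $\tau_j\mapsto\xi_j$. So it has a basis of monomials $\xi^R\tau'^E$, square-free in
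$$\tau'_j=\tau_j-\tau_0\xi_j\quad(j\ge1),$$
and $\mathcal A_*=h_*A\oplus\tau_0h_*A$.

Write $\xi(x)=\sum_{j\ge0}\xi_jx^{p^j}$, and similarly $\tau(x)$ and $\tau'(x)$, with $\xi_0=1$ and $\tau_0'=0$. Let $[x^m]$ denote the coefficient of $x^m$, and put
$$\omega_{i,v}=[x^m]\ \tau'(x)\,\xi(x)^{k-1}.$$
We write $\doteq$ for equality up to a unit scalar.

**Lemma 3.2.** $\gamma_*\iota_0\doteq\xi_i^{p^v}\otimes\iota_0$ and $\gamma_*\iota_1\doteq\omega_{i,v}\otimes\iota_0$.

*Proof.* Nonequivariantly, $SP\,Y_0=K(\mathbb Z/p,1)$. Its mod $p$ cohomology has basis $x^n$, $sx^n$, where $|s|=1$ and $x=\beta s$. Milnor's coaction is $x\mapsto\xi(x)$, $s\mapsto s+\tau(x)$.

By Lemma 3.1, the underlying module of $M_k$ is $\Sigma^{2k-1}H\mathbb F_p$. The projection $c_k$ is therefore a nonzero multiple of $sx^{k-1}$. In $h_*(A\otimes M_k)=\Sigma^{2k-1}\mathcal A_*$, the bottom and top cells of $P_kY_0$ correspond to $1$ and $\tau_0$, up to units.

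So, up to units, $g^{Y_0}_{m,k}$ sends the top class of $h_*M_m$ to
$$[x^m]\,\tau(x)\xi(x)^{k-1}=\omega_{i,v}+\tau_0\xi_i^{p^v},$$
and the bottom class to $[x^{m-1}]\,\xi(x)^{k-1}$.

The latter is zero. Indeed, every exponent in $\xi(x)^{k-1}=\prod_{w<v}(\xi(x)^{p^w})^{p-1}$ has base-$p$ digit sum at most $v(p-1)$, whereas $m-1$ has digit sum $\ell(p-1)$. Dualizing gives the lemma. ∎

Call a module map $f_{i,v}:\Sigma^{W_m-W_k}\Theta_v\to A$ *admissible* if it sends $\iota_0$ and $\iota_1$ to unit multiples of $\xi_i^{p^v}$ and $\omega_{i,v}$.

**Lemma 3.3.** Admissible maps exist.

*Proof.* By Lemma 2.1(3), $\theta_\ell$ acts by zero on $\Theta_v$, and hence on $M_k$. So $1\otimes\iota:M_k\to M_k\otimes\Theta_\ell$ has a retraction.

Regard $\gamma$ as an element of $\pi_{W_m}(A\otimes M_k\otimes\Theta_\ell)$. By Lemma 3.2, its image in $h_*$ has the form $y\otimes\iota_0$. Applying the retraction gives an element of $\pi_{W_m}(A\otimes M_k)$ with image $y$. Its adjoint is admissible. ∎

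## 4. Proof of Theorem A

### A criterion for equivalences

The following lemma adapts the method of [SW] to an arbitrary finite group.

**Lemma 4.1.** Let $X$ and $Z$ be connective $G$-spectra, with $X$ a wedge of finite $G$-spectra. Suppose that, for each nontrivial $p$-subgroup $K$, the groups $H_n(\Phi^KX;\mathbb F_p)$ and $H_n(\Phi^KZ;\mathbb F_p)$ have the same finite dimension for every $n$. Then any $H$-module map $f:H[X]\to H[Z]$ that is an underlying equivalence is an equivalence.

*Proof.* We first claim that, for a wedge $T$ of finite $C_p$-spectra,
$$\pi_*\Phi^{C_p}(\mathbb F\wedge T)\to\pi_*(\mathbb F\wedge T)^{tC_p} \tag{5}$$
is injective. Each element comes from a finite subwedge, which is a retract, so we may assume $T$ is finite.

In that case the natural map $\mathbb F^{tC_p}\wedge\Phi^{C_p}T\to(\mathbb F\wedge T)^{tC_p}$ is an equivalence, as one checks on $S^0$ and $C_{p+}$. So (5) is obtained by tensoring $H_*(\Phi^{C_p}T;\mathbb F_p)$ with $\pi_*\Phi^{C_p}\mathbb F\to\pi_*\mathbb F^{tC_p}$. This last map is the inclusion of the nonnegative degrees, which proves the claim.

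We now show that $\Phi^Kf$ is an equivalence, by induction on $|K|$. Only nontrivial $p$-groups $K$ need attention. Choose $K'\triangleleft K$ of index $p$.

The $K/K'$-ring spectrum $\Phi^{K'}H$ is connective. Its $\underline\pi_0$ is the quotient of $\underline{\mathbb Z}_{(p)}$ by transfers from subgroups not containing $K'$, and these are divisible by $p$. Truncation therefore gives a ring map $\Phi^{K'}H\to\mathbb F$; compare the modified geometric fixed points of [BWZZ]. Base change of $\Phi^{K'}f$ gives a map of $K/K'$-spectra
$$f':\mathbb F\wedge\Phi^{K'}X\to\mathbb F\wedge\Phi^{K'}Z .$$

By induction $f'$ is an underlying equivalence, so it is an equivalence on Tate spectra. By (5), $\Phi^{K/K'}f'$ is injective on homotopy. By the dimension hypothesis, it is bijective.

Finally, $\Phi^{K/K'}f'$ is the base change of $\Phi^Kf$ along $\Phi^KH\to\Phi^{K/K'}\mathbb F$. This map of connective rings is an isomorphism on $\pi_0$. Base change therefore preserves the lowest nonzero homotopy group of a connective module, so the cofiber of $\Phi^Kf$ is zero. ∎

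**Proposition 4.2.** Choose any admissible maps $f_{i,v}$. Form (1) using $f_{i,v}$ and $f_{i,v}\circ\iota$ in place of $\hat\xi_{i,v}$ and $\xi_{i,v}$. The resulting map is an equivalence.

*Proof.* By (3), the source is $H[X]$, where
$$X=\bigwedge_{i\geq1} X_i,\qquad X_i=S^0\vee\bigvee_{r\ge1}S^{W_{rp^i}-W_r-L^{rp}}\wedge\Sigma Y_{\nu(r)}.$$
This is a wedge of finite $G$-complexes. We verify the other hypotheses of Lemma 4.1, with $Z=H$.

*The underlying map.* Give $\xi^R\tau'^E$ the multidegree $R+E$. Order multidegrees by comparing them at the largest index where they differ.

A product of basis monomials involves only multidegrees at least the sum of those of the factors. For odd $p$ this is clear. For $p=2$ it follows from $(\tau_j')^2=\xi_{j+1}+\xi_1\xi_j^2$.

If $p^v$ powers of $p$ sum to $p^{i+v}$, then either all equal $p^i$ or one exceeds $p^i$. So
$$\omega_{i,v}=\xi_i^{p^v-1}\tau'_i+\text{terms of larger multidegree}.$$
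The two classes of the summand $(i,r)$ therefore have leading terms $\xi_i^r$ and $\xi_i^{r-1}\tau_i'$, up to units. Their products over $i$ have each basis monomial as leading term exactly once. Thus the map is an isomorphism on $h_*$. Both sides have finite type over $\mathbb Z_{(p)}$, so it is an underlying equivalence.

*Fixed points of $H$.* The Poincaré series of $\mathcal A_*$ is
$$\mathcal A(t)=\prod_{i\ge1}\frac{1+t^{2p^{i-1}-1}}{1-t^{2p^i-2}},$$
which equals $\prod_{i\geq1}(1-t^{2^i-1})^{-1}$ when $p=2$.

Let $K\ne1$ be a $p$-subgroup. Then $\Phi^KH$ is an $H\mathbb Z$-algebra with $\pi_0=\mathbb F_p$, so it is a wedge of suspensions of $H\mathbb F_p$. Its homotopy depends only on the Frattini quotient of $K$, because the universal space for proper subgroups is pulled back from that quotient.

For $C_p$, this homotopy has Poincaré series $1/(1-t^2)$. For $C_2\times C_2$, Holler and Kriz [HoK] show that $\pi_*\Phi^K\mathbb F$ has series $(1+t)/(1-t)^2$, so $\pi_*\Phi^KH$ has series $1/(1-t)^2$. The mod $p$ homology of $\Phi^KH$ therefore has series
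$$\frac{\mathcal A(t)}{1-t^2}\quad(K\text{ cyclic}),\qquad\frac{\mathcal A(t)}{(1-t)^2}\quad(K\text{ noncyclic}). \tag{6}$$

*Fixed points of $X$.* Write $K\cap SO(2)=C_{p^j}$. Put $\epsilon=2$ if $K\subset SO(2)$ and $\epsilon=1$ otherwise; in the second case $p=2$. Put $z=t^\epsilon$. Then $\dim W_n^K=\epsilon\lfloor n/p^j\rfloor$.

The mod $p$ homology of $\Phi^K\operatorname{cofib}(\theta_v:S^{-\delta_v}\to S^0)$ has series
$$1+t\quad(v\ge j),\qquad 1+t/z\quad(v=j-1),\qquad 0\quad(v<j-1).$$
Indeed, on fixed points the power map is, respectively, a self-map of $S^\epsilon$ of degree $p$ or $0$, the inclusion $S^0\to S^\epsilon$, or the identity of $S^0$.

Suppose $j\ge1$. Only $r=p^{j-1}(pb+c)$ with $0\le c<p$ contributes. For such $r$, the fixed dimension of $W_{rp^i}-W_r$ is $\epsilon(b(p^i-1)+cp^{i-1})$. So $X_i^K$ has series
$$1+\frac{(1+t)z^{p^i-1}+(1+t/z)\sum_{c=1}^{p-1}z^{cp^{i-1}}}{1-z^{p^i-1}}
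=\frac{1-z^{p^i}}{1-z^{p^{i-1}}}\cdot\frac{1+tz^{p^{i-1}-1}}{1-z^{p^i-1}}.$$
The product over $i$ is
$$\frac1{1-z}\prod_{i\ge1}\frac{1+tz^{p^{i-1}-1}}{1-z^{p^i-1}}.$$
For $z=t^2$ this is $\mathcal A(t)/(1-t^2)$. For $z=t$ and $p=2$ it is $\mathcal A(t)/(1-t)^2$.

If $j=0$, then $K$ is generated by a reflection, and the series is
$$\prod_{i\geq1}\frac{1+t^{2^i}}{1-t^{2^i-1}}=\frac{\mathcal A(t)}{1-t^2}.$$
In every case the answer agrees with (6). ∎

### Adjusting the bottom cells

It remains to find an admissible map whose bottom cell is exactly $\xi_{i,v}$. Keep the notation $\ell,k,m$ of (4). Both requirements are preserved by restriction, so we may enlarge $G$ to contain $C_{p^{\ell+1}}$.

Use Lemma 3.3 and Proposition 4.2 to write
$$A\simeq H\vee A'\vee A''.$$
Here $A'$ is the wedge of those tensor products having a factor $(j,r)$ with $\nu(r)<\ell$, and $A''$ is the wedge of the remaining nonempty products. By Lemma 2.1(3), $\theta_\ell$ acts by zero on $A'$.

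We claim that $\pi_{W_m-W_k}(H\vee A'')=0$. For $H$, the group is $\tilde H^0(S^{W_m-W_k}/G;\mathbb Z_{(p)})=0$.

The factor $(j,r)$ is $\Sigma^UHQ_{\nu(r)}$, where
$$U=L^r+L^{r+1}+\dots+L^{rp^j}-L^{rp}.$$
This is an actual representation containing $L^r$, so every factor is $1$-connective by (3). In $A''$ we have $m\mid r$, and $U$ contains $L^{r+1}+\dots+L^{r+m-1}=W_{m-1}$. Desuspend one factor of a given product by $W_m-W_k$. There are two cases.

- If $\nu(r)>\ell$, then $U$ also contains $L^{r+m}=\lambda_\ell$. The summand $L^r$ remains, so the desuspended factor is still $1$-connective.
- If $\nu(r)=\ell$, use $L^r=\lambda_\ell$. The desuspended factor is $\Sigma^{U'}HQ_\ell$ for an actual representation $U'$. It is connective, and its $\pi_0^G$ is a quotient of $Q_\ell(G/G)=0$.

Any further factor makes the product $1$-connective. This proves the claim, so $\xi_{i,v}\in\pi_\star A'$.

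Also, $h_*A''$ begins in degree $2m(p-1)>2m-2k+1$. Hence $\xi_i^{p^v}$ and $\omega_{i,v}$ lie in $h_*A'$.

Choose a retraction $A'\otimes\Theta_\ell\to A'$ of $1\otimes\iota$, and define
$$\hat\xi_{i,v}:\ \Sigma^{W_m-W_k}\Theta_v\xrightarrow{\gamma}A\otimes\Theta_\ell\to A'\otimes\Theta_\ell\to A'\to A .$$
By (4), its bottom cell is $\xi_{i,v}$, and so $\theta_v\xi_{i,v}=0$. By Lemma 3.2 it is admissible. Proposition 4.2 now gives (1). Finally, $\mathbb F\wedge\mathbb F\simeq(\mathbb F\otimes A)/p\simeq(\mathbb F\vee\Sigma\mathbb F)\otimes A$. This proves Theorem A. ∎

## 5. Proof of Theorem B

Parts (1) and (2) were proved in Section 2.

(3) Put $J=\Sigma^{1-\delta_v}H$. The module $\Theta_v\otimes\Theta_v$ has a $\Sigma_2$-equivariant filtration with layers $H$, $J\vee J$ and $J\otimes J$. The swap exchanges the two middle summands and acts by $-1$ on the top layer.

Since $2$ is invertible, the invariants form a summand with layers $H$ and $J$. The map $\iota\otimes1:\Theta_v\to\Theta_v\otimes\Theta_v$, followed by projection to this summand, is an equivalence on both layers. So $\iota\otimes1$ splits. Its cofiber is $\Sigma^{1-\delta_v}\Theta_v$.

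(4) Put $\mathbb T=SO(2)$ and $C=C_{2^{v+1}}$, and let $\sigma$ be the sign representation of $C$. Then $S:=S(\lambda_{v+1})=\mathbb T/C$. The coordinate $\zeta$ identifies $Y_v$ with $\mathbb T_+\wedge_CS^\sigma$.

As a $C$-spectrum, $Y_v$ has cells $S^\sigma$ and $S^{\sigma+1}$. It is thus the cofiber of a self-map of $S^\sigma$, which we may take to have underlying degree $2$. Therefore $Y_v\wedge Y_v=\mathbb T_+\wedge_C(S^\sigma\wedge Y_v)$ is the cofiber of a self-map of
$$\mathbb T_+\wedge_CS^{2\sigma}=S_+\wedge S^{\lambda_v}$$
that acts by $2$ on underlying homology.

By Atiyah duality, the group of $H$-linear self-maps of $H[S_+]$ is $H^1((S\times S)/G;\mathbb Z_{(2)})$. It is torsion-free, so it injects into the underlying group of self-maps, which is detected by homology. Our self-map therefore becomes $2$ after smashing with $H$, and $H[Y_v\wedge Y_v]\simeq\Sigma^{\lambda_v}N_v$.

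The first formula now follows from (3) and $S_+\wedge S^{\lambda_{v+1}}\cong S_+\wedge S^2$.

For the second, $C$ acts trivially on $S$, so $Y_v\wedge S_+\cong Y_v\wedge S^1_+$ with trivial action on $S^1$. Also $\Theta_v/2\simeq\Theta_v\vee\Sigma\Theta_v$ by Lemma 2.1(2). ∎

## 6. Proof of Theorem C

Use a bar for images under the right unit. The splitting of $H[\mathbb P_+]$ expresses every class in $A^\star(\mathbb P)$ uniquely as a series in the $c_m$. By definition,
$$\bar c_k=\sum_mg_{m,k}\,c_m .$$
On the $k$-th symmetric power, $c_k$ comes from the collapse map to $S^{W_k}$, so $\bar c_k=c_k$ there. Hence $g_{k,k}=1$, and $g_{m,k}=0$ for $m<k$. Also $g_{m,0}=0$ for $m>0$.

### Two product formulas

Let $\mu_{a,b}$ be the class of the quotient map $S^{W_a}\wedge S^{W_b}\to S^{W_{a+b}}$. It is spherical and has degree $\binom{a+b}a$. Let $t_{a,b}$ be the class of its transfer $[y]\mapsto\sum_{|I|=a}[y_I\wedge y_{I^c}]$, which has degree one.

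Let $I$ now be the set of carry positions in $a+b$. Kummer's theorem says that $\nu\binom{a+b}{a}=|I|$. So (2) and Lemma 2.2 give
$$\mu_{a,b}\doteq\prod_{w\in I}\theta_w,\qquad t_{a,b}=\prod_{w\in I}\kappa_w. \tag{7}$$

The definitions give $e_ae_b=\mu_{a,b}e_{a+b}$ and $c_k(yy')=\sum_{i+j=k}\mu_{i,j}c_i(y)c_j(y')$. Hence
$$\mu_{a,b}\,g_{a+b,k}=\sum_{i+j=k}\mu_{i,j}\,g_{a,i}\,g_{b,j}. \tag{8}$$

The cup product $c_{k_1}\cdots c_{k_n}$ is a sum over $n$-tuples of subsets of sizes $k_1,\dots,k_n$. Group these by the sizes $m_S$ of the regions of their Venn diagram, indexed by the nonempty $S\subset\{1,\dots,n\}$. This gives
$$c_{k_1}\cdots c_{k_n}=\sum_{\mathbf m}\Big(t_{\mathbf m}\prod_Sa_{W_{m_S}}^{|S|-1}\prod_{j=1}^n\mu_{(m_S)_{S\ni j}}\Big)\,c_{\sum m_S}, \tag{9}$$
summed over $\mathbf m=(m_S)$ with $\sum_{S\ni j}m_S=k_j$. Here $t$ and $\mu$ are iterated in the evident way. The three factors split a configuration into regions, duplicate each region diagonally, and reassemble the $n$ subsets.

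**Lemma 6.1.** For every $w\geq0$, we have $\bar c_{p^w}=\sum_{i\ge0}\xi_{i,w}\,c_{p^{i+w}}$.

*Proof.* Let $J_w\subset\pi_\star A$ be the annihilator of $\theta_w$. An element of $J_u$ extends over $\Theta_u$, so $J_u\subset J_w$ for $u<w$ by Lemma 2.1(3). Moreover $\bar\kappa_u-\kappa_u\in J_u$, since $\theta_u$ is spherical and $\theta_u\kappa_u=p$.

We prove the lemma by induction on $w$, together with the statement
$$(*_w)\qquad g_{m,k}\in J_w\quad\text{whenever } k<p^{w+1}\text{ and }m>k.$$

Let $k=p^w$, and let $m>k$ not be a power of $p$. Write $m=a+b$ with $a,b>0$ and no carries, so that $\mu_{a,b}$ is a unit. In (8), the terms with $i=0$ or $j=0$ vanish; for $w=0$ there are no others. In any other term, $\theta_{w-1}$ divides $\mu_{i,j}$, and either $a>i$ or $b>j$. That term vanishes by $(*_{w-1})$. So $g_{m,k}=0$, which proves the lemma for $w$.

The statement $(*_w)$ says that $\bar c_k\equiv c_k$ coefficientwise modulo $J_w$, for $k<p^{w+1}$. We prove it by induction on $k$.

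If $k=p^u$, it follows from the lemma for $u$ and from $\theta_u\xi_{i,u}=0$.

Otherwise write $k=a+b$ with $a,b>0$ and no carries. By (7) and (9), $c_k-c_ac_b$ is a combination of the $c_n$ with $n<k$. Its coefficients are products of spherical classes and of classes $\kappa_u$ with $u<w$. The two units agree modulo $J_w$ on all of these ingredients, and hence on $c_k$. ∎

Now expand the class $c_{p^v}$ of the third factor of $H\wedge H\wedge H$ in terms of the classes of the first factor. Do this once directly, and once through the second factor. Comparing coefficients gives the coproduct formula.

**Lemma 6.2.** $c_{p^v}^{\,p}\equiv\kappa_v\,c_{p^{v+1}}+\alpha_v\,c_{p^v}$ modulo $p\,H^\star(\mathbb P)$.

*Proof.* Apply (9) with $n=p$ and all $k_j=k=p^v$. Cyclic permutation of $\{1,\dots,p\}$ preserves the coefficients, so modulo $p$ only invariant $\mathbf m$ contribute.

Suppose such an $\mathbf m$ has an entry strictly between $0$ and $k$. Then it has at least two, so one of them, $m_S$, is indexed by a proper subset $S$. Put $w=\nu(m_S)$.

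The coefficient is divisible by $\mu_{m_S,k-m_S}$, and hence by $\theta_w$. The $p$ translates of $S$ are distinct and have the same entry. Adding these $p$ entries produces a carry at position $w$, so $\kappa_w$ divides $t_{\mathbf m}$. The coefficient is thus divisible by $\theta_w\kappa_w=p$.

In the remaining cases, the sets $S$ with $m_S=k$ form an invariant partition of $\{1,\dots,p\}$. The discrete partition contributes $\kappa_vc_{pk}$, and the one-block partition contributes $\alpha_vc_k$. ∎

The kernel of the multiplication $\pi_\star A\to\pi_\star H$ is isomorphic to the cokernel of the left unit. It is therefore killed by $p$, by Theorem A and Lemma 2.1(2). So $p\bar y=py$ for every $y\in H^\star(\mathbb P)$.

Apply both units to Lemma 6.2 and subtract. Using Lemma 6.1 and $p\xi_{i,v}=0$ for $i\geq1$, we get
$$\sum_{i\ge1}\xi_{i,v}^{\,p}\,c_{p^{i+v}}^{\,p}
=\bar\kappa_v\sum_{i\ge0}\xi_{i,v+1}\,c_{p^{i+v+1}}-\kappa_v\,c_{p^{v+1}}+\alpha_v\sum_{i\ge1}\xi_{i,v}\,c_{p^{i+v}}.$$

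For $i\ge1$, the class $\alpha_{i+v}$ is divisible by $a_{\lambda_{v+1}}=\theta_va_{\lambda_v}$, so it kills $\xi_{i,v}$. By Lemma 6.2, the left side is therefore $\sum_{i\ge1}\kappa_{i+v}\xi_{i,v}^pc_{p^{i+v+1}}$. Comparing coefficients of $c_{p^{i+v+1}}$ completes the proof of Theorem C. ∎

## 7. Proof of Corollary D

(1) Stable operations $\mathbb F\to\Sigma^V\mathbb F$ are the same as $H$-module maps $A\otimes H/p\to\Sigma^V\mathbb F$.

Since $\kappa_v\theta_v=p$, the mod $p$ reduction of $\kappa_v$ extends to a map $\Theta_v\to\Sigma^{-\delta_v}\mathbb F$. This map and the boundary map $\Theta_v\to\Sigma^{1-\delta_v}\mathbb F$ give the basis dual to $\iota_0,\iota_1$. The same holds for $H/p$, with the identity and the Bockstein.

By Theorem A, products of these maps give equivariant operations whose underlying operations form a basis of the Steenrod algebra. Since $G$ is a $p$-group, there are orientation classes $u_{\lambda_v}\in\pi_{2-\lambda_v}\mathbb F$ with underlying class $1$. Multiplying by these puts any finitely many lifts of the same underlying degree into a common $RO(G)$-degree, where they can be added.

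(2) A suspension of $M=\mathbb F\otimes\Theta_0$ is a retract of $\mathbb F\wedge\mathbb F$. Suppose $\pi_\star M$ is flat. The $\mathbb F$-linear dual $DM$ is built from two representation cells, so
$$\pi_\star DM\otimes_{\pi_\star\mathbb F}\pi_\star M\cong\pi_\star(DM\otimes_{\mathbb F}M).$$
Hence the identity of $M$ is a finite sum of composites $M\to\Sigma^V\mathbb F\to M$.

One of these is nonzero on the underlying group $\pi_0M=\mathbb F_p$. The composite in the opposite order is then a unit of $\pi_0^G\mathbb F=\mathbb F_p$, so $\Sigma^V\mathbb F$ is a retract of $M$. This is impossible, because $\Phi^{C_{p^2}}M=0$ and $\Phi^{C_{p^2}}\mathbb F\ne0$. ∎
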